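\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand\on{\operatorname}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\sO{\mathscr{O}}
\newcommand\sX{\mathscr{X}}
\newcommand\sY{\mathscr{Y}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fq{\mathfrak{q}}

\begin{document}

\title{Local systems over cyclotomic fields: descent and finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

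\begin{abstract}
Let $X$ be a normal variety over a number field $k$, and let $\ell$ be an odd prime. We prove that a semisimple $\ell$-adic local system on $X_{\Qb}$ which is defined over $k(\mu_\infty)$ and is quasi-unipotent at infinity is already defined over a number field. One may replace $k(\mu_\infty)$ by the field generated by all roots of all elements of $k$, or by $k^{\mathrm{ab}}$ if $k$ has no CM subfield. This converse to Grothendieck's monodromy theorem extends to every rank the finiteness of the $\ell$-primary torsion of abelian varieties over cyclotomic fields.

For instance, if $X$ is proper, a mod $\ell$ representation of its geometric fundamental group has only finitely many semisimple $\Ql$-lifts defined over $k(\mu_\infty)$. On an affine curve such lifts can move in families. We show that these families are quasi-finite over the space of local monodromy eigenvalues, and that their arithmetic members are Zariski dense.
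\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the following question: can a local system on a variety over $\Qb$ be defined over a cyclotomic tower without being defined over any number field?

In rank one, on a smooth proper variety, the answer is no. This amounts to the finiteness of the $\ell$-primary torsion of an abelian variety over $k(\mu_\infty)$ \cite{imai, ribet}. In higher rank the Galois group acts non-linearly on the space of local systems. Pappas \cite{pappas} showed that the local systems on a curve which are defined over a cyclotomic tower form the critical set of a collection of rigid analytic functions. To our knowledge it was not known whether this set can have positive dimension on a proper curve. We answer the question in every rank, for odd $\ell$.

\subsection{Main results}
Fix a number field $k\subset\Qb$, an odd prime $\ell$, and a normal, geometrically connected variety $X/k$. Put $\pi=\pi_1^{\text{\'et}}(X_{\Qb})$. Representations over local fields and over $\Ql$ are always assumed continuous. The group $G_k=\on{Gal}(\Qb/k)$ acts on isomorphism classes of representations of $\pi$ by
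$$(\sigma\rho)(g)=\rho(\tilde\sigma^{-1}g\tilde\sigma),$$
where $\tilde\sigma\in\pi_1^{\text{\'et}}(X)$ lifts $\sigma$.

\begin{defn}
Let $\rho:\pi\to GL_n(\Ql)$ be semisimple, and let $k\subset K\subset\Qb$.
\begin{enumerate}
\item $\rho$ is \emph{$K$-invariant} if $\sigma\rho\simeq\rho$ for all $\sigma\in G_K$. This holds, for example, if $\rho$ extends to $\pi_1^{\text{\'et}}(X_K)$.
\item $\rho$ is \emph{arithmetic} if its $G_k$-orbit is finite. By \cite[Proposition 3.1.1]{litt}, it is equivalent to ask that $\rho$ extend to $\pi_1^{\text{\'et}}(X_{k'})$ for some finite extension $k'/k$.
\item $\rho$ is \emph{quasi-unipotent at infinity} if, after pullback to any smooth connected curve over $\Qb$, all eigenvalues of local monodromy at the punctures are roots of unity. This is automatic if $X$ is proper.
\end{enumerate}
\end{defn}

For a number field $k_1$, write $k_1^{\mathrm{rad}}$ for the field generated by all roots of all elements of $k_1$.

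\begin{defn}
A subfield of $\Qb$ is \emph{of cyclotomic type} if it is contained in a compositum $F^{\mathrm{ab}}k_1^{\mathrm{rad}}$, where $F$ and $k_1$ are number fields and $F$ has no CM subfield.
\end{defn}

\begin{example}
The fields $k(\mu_{\ell^\infty})\subset k(\mu_\infty)\subset k^{\mathrm{rad}}$ are of cyclotomic type. So is $k^{\mathrm{ab}}$ if $k$ has a real place. The class is closed under finite extensions, since one may enlarge $k_1$.
\end{example}

\subsubsection{Descent}
The following is our main theorem.

\begin{theorem}\label{descent}
Let $K\supset k$ be of cyclotomic type, and let $\rho:\pi\to GL_n(\Ql)$ be semisimple and $K$-invariant. Then $\rho$ is arithmetic if and only if it is quasi-unipotent at infinity.
\end{theorem}

The ``only if'' direction is Grothendieck's monodromy theorem. The converse has the following consequence. We say that $\rho$ \emph{lifts} a semisimple mod $\ell$ representation $\bar\rho$ if $\bar\rho$ is its semisimplified reduction.

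\begin{corollary}\label{proper-finiteness}
Suppose that $X$ is proper and $K\supset k$ is of cyclotomic type.
\begin{enumerate}
\item Each semisimple $\bar\rho:\pi\to GL_n(\overline{\mathbb{F}}_\ell)$ has only finitely many semisimple $K$-invariant lifts to $GL_n(\Ql)$, up to isomorphism.
\item If $\mathbb{Q}_\ell\subset L\subset\Ql$ has finite residue field, there are only finitely many semisimple $K$-invariant representations $\pi\to GL_n(L)$, up to isomorphism.
\end{enumerate}
\end{corollary}

\begin{remark}
Let $\mathbb{L}$ be a geometrically irreducible $\Ql$-local system on $X_K$, quasi-unipotent at infinity, with $X$ smooth. By Theorem \ref{descent} and Schur's lemma, $\mathbb{L}$ comes from a local system over a number field, after a finite extension of $K$ and a twist by a Galois character. By \cite{petrov}, the adjoint of the latter is de Rham. Thus local systems over $\mathbb{Q}^{\mathrm{ab}}$ are constrained by $\ell$-adic Hodge theory, although $G_{\mathbb{Q}^{\mathrm{ab}}}$ is a projective profinite group.
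\end{remark}

\begin{remark}
The condition on $F$ cannot be dropped. Take $k=\mathbb{Q}(i)$, and let $X$ be the elliptic curve $y^2=x^3-x$. Every character of $\pi$ is $k^{\mathrm{ab}}$-invariant, but only those of finite order are arithmetic.
\end{remark}

\begin{remark}
Our results have two limitations. First, we assume $\ell$ odd in order to apply Gaitsgory's theorem on de Jong's conjecture. For $n\leq 2$ that conjecture is known for all $\ell$ \cite{dejong}, and everything here then holds for $\ell=2$ as well. Second, Ribet's theorem bounds all torsion at once, whereas we fix the residual representation. We do not prove that only finitely many $\bar\rho$ admit $K$-invariant lifts.
\end{remark}

\subsubsection{Families}
Without quasi-unipotence there are many non-arithmetic examples. Every character of the geometric fundamental group of $\mathbb{G}_m$ is $k(\mu_\infty)$-invariant. So is every irreducible rank two local system on $\mathbb{P}^1\setminus\{0,1,\infty\}$, by rigidity. We show that every $K$-invariant local system is rigid in a weak sense.

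\begin{theorem}\label{quasi-finite}
Let $X$ be a smooth curve, and let $\gamma_1,\dots,\gamma_r\in\pi$ generate inertia groups at its punctures. Let $K\supset k$ be of cyclotomic type. Given $\bar\rho$ and polynomials $P_1,\dots,P_r\in\Ql[t]$, there are only finitely many semisimple $K$-invariant lifts $\rho$ of $\bar\rho$ such that
$$\det(t-\rho(\gamma_i))=P_i(t)\qquad (1\leq i\leq r).$$
\end{theorem}

Our last result says that the non-arithmetic examples are interpolations of arithmetic ones. It also applies to some other towers. Call $K$ \emph{cohomological} if it is the extension of $k$ cut out by $H^i(Y_{\Qb},\mathbb{Q}_\ell)$ for some $i$ and some smooth projective $Y/k$. An example is the $\ell^\infty$-division field of an abelian variety.

\begin{theorem}\label{density}
Let $X$ be a smooth curve. Let $K/k$ be a Galois extension which is either of cyclotomic type or cohomological. In the deformation space of any $\bar\rho$, the $K$-invariant points form a closed subset in which the arithmetic points are Zariski dense.
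\end{theorem}

The deformation space is defined in Section \ref{deformations}.

\subsection{Overview of the proof}
\subsubsection{Sketch proof of Theorem \ref{density}}
Choose a Frobenius element $\varphi$ at a good place. The fixed scheme of each power of $\varphi$ is finite modulo $\ell$, by de Jong's conjecture. It is reduced in characteristic zero, by the theory of weights. An argument in commutative algebra (Proposition \ref{closing}) shows that these two properties force periodic points to be dense in every $\varphi$-stable closed subset, however singular.

It remains to see that a $K$-invariant periodic point has finite orbit under all of $G_k$. The Galois group moves such a point along $\ell$-adic analytic arcs. The directions supplied by $\on{Gal}(K/k)$ have weight $\leq 0$, while tangent vectors to the deformation space have weight $\geq 1$. So the arcs are constant.

\subsubsection{Sketch proof of Theorem \ref{descent}}
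We reduce to an irreducible $\rho$ on a curve. If $\rho$ is not arithmetic, it lies on a positive-dimensional family of $K$-invariant representations with fixed local eigenvalues. We choose a sufficiently general arithmetic member $\rho'$ of this family. Its tangent space yields a non-zero subrepresentation of the parabolic cohomology of $\on{ad}\rho'$ on which $G_K$ acts trivially.

This subrepresentation has weight one, and it is Hodge--Tate by a theorem of Petrov. But a Hodge--Tate representation which is trivial on $G_K$ contains a Tate twist after a finite extension, and Tate twists have even weight.

\subsection{Comparison to previous work}
Imai \cite{imai} proved that an abelian variety with good reduction over an $\ell$-adic field has finite torsion over the $\ell$-cyclotomic tower. Ribet \cite{ribet} proved finiteness over $k(\mu_\infty)$ for number fields $k$. There are variants for $k^{\mathrm{ab}}$ \cite{zarhin}, for higher cohomology \cite{rs}, and for Kummer extensions \cite{kt, mo}. All of these concern linear Galois actions.

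Litt \cite[Theorem 1.1.3]{litt} proved that arithmetic points are discrete in the deformation space. In Corollary \ref{proper-finiteness} the field $K$ is infinite over $k$, arithmeticity is a conclusion, and the coefficient field may be infinitely ramified. For a proper curve over a number field, Theorem \ref{descent} identifies the locus studied by Pappas \cite{pappas} with Litt's discrete set. We use two techniques from \cite{litt}. One is the interpolation of the Galois action by the lemma of Bell--Ghioca--Tucker and Poonen \cite{bgt, poonen}. The other is the weight argument at an irreducible periodic point, which we extend to reducible points in Lemma \ref{cotangent}.

The idea of producing Frobenius-periodic points from finiteness modulo $\ell$ is due to de Jong \cite{dejong} and Drinfeld \cite{drinfeld}. Over finite fields, Esnault and Kerz \cite{ek} conjectured density of periodic points in every Frobenius-stable closed subset, and proved it for the whole deformation space of a curve. We need such a statement as a tool, for subsets whose geometry is unknown, so we include a full proof. Theorem \ref{density} concerns the stronger condition of finite orbit under the Galois group of a number field. In characteristic zero, arithmetic points need not be dense in the whole deformation space: Landesman and Litt \cite{ll} show this for generic curves.

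\section{Preliminaries on deformation spaces}
From now on $X$ is a smooth curve, except where we say otherwise.

\subsection{Deformations of determinants}\label{deformations}
Let $E\subset\Ql$ be finite over $\mathbb{Q}_\ell$, with ring of integers $\sO$ and residue field $\mathbb{F}$. We enlarge $E$ when convenient. Let $\bar\rho:\pi\to GL_n(\mathbb{F})$ be semisimple. Let $R$ be the universal deformation $\sO$-algebra of the determinant of $\bar\rho$, in the sense of Chenevier, and let $T:\pi\to R$ be the universal trace. As $\pi$ is topologically finitely generated, the following hold.

\begin{enumerate}
\item[(R1)] $R$ is a complete Noetherian local ring with residue field $\mathbb{F}$. It is topologically generated over $\sO$ by the coefficients of the characteristic polynomials of elements of $\pi$ \cite[\S3, especially Propositions 3.3 and 3.7]{chenevier}.
\item[(R2)] The Cayley--Hamilton quotient $\mathscr{E}$ of $R[[\pi]]$ is a finite $R$-module, and $\pi\to\mathscr{E}^\times$ is continuous \cite[Proposition 3.6]{we}. Any representation whose determinant is a specialization of the universal one factors through $\mathscr{E}$.
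\item[(R3)] A determinant over an algebraically closed field comes from a unique semisimple representation \cite[Theorem 2.12]{chenevier}.
\item[(R4)] A determinant over a complete local ring with algebraically closed residue field, whose reduction is irreducible, comes from a representation. This representation is unique up to conjugacy \cite[Theorem 2.22]{chenevier}.
\end{enumerate}

The \emph{deformation space} $\sX$ is the set of continuous $\sO$-algebra maps $x:R\to\Ql$. By (R2) and (R3), its points correspond to the isomorphism classes of semisimple lifts $\rho_x$ of $\bar\rho$. We write $f(x)$ for $x(f)$. Closed subsets of $\sX$ are the zero sets of ideals of $R$.

The ring $R[1/\ell]$ is Jacobson, and its residue fields at maximal ideals are finite over $E$. So irreducible closed subsets $Z\subset\sX$ correspond to quotients $A$ of $R$ which are domains of characteristic zero. Such an $A$ is finite over a subring $\sO[[t_1,\dots,t_d]]$, and we put $\dim Z=d$. The set $Z$ is finite if $d=0$ and uncountable otherwise.

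For $x\in\sX$, let $\fm_x$ be the kernel of $R\otimes_\sO\Ql\to\Ql$, and let $T_x=(\fm_x/\fm_x^2)^\vee$. If $\rho_x$ is irreducible, (R4) gives $T_x=H^1(\pi,\on{ad}\rho_x)$, where $\on{ad}\rho=\rho\otimes\rho^\vee$.

\subsection{Galois actions and weights}\label{galois}
After a finite extension of $k$, we may assume that $G_k$ fixes $\bar\rho$ and each puncture of $X$. Then $G_k$ acts continuously on $R$, with $(\sigma f)(x)=f(\sigma^{-1}x)$. In particular, if an open subgroup preserves a closed subset of $\sX$, then a smaller open subgroup preserves each of its irreducible components.

Let $\chi:G_k\to\widehat{\mathbb{Z}}^\times$ be the cyclotomic character. Recall that
\begin{equation}\label{branch-cycle}
\tilde\sigma\gamma_i\tilde\sigma^{-1}\text{ is conjugate in $\pi$ to }\gamma_i^{\chi(\sigma)}.
\end{equation}
For a representation $M$ of $\pi$, let $H^1_{\mathrm{par}}(M)\subset H^1(\pi,M)$ be the space of classes which vanish on the inertia group at every puncture.

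Choose a place $v$ of $k$ at which the compactification of $X$, with its punctures, has good reduction. We require that its residue characteristic $p$ not divide $\ell\cdot\#\bar\rho(\pi)$. When a cohomological $K$ is under discussion, we also require good reduction of $Y$ at $v$. Let $X_v/\mathbb{F}_q$ be the reduction of $X$, and let $\varphi$ be a lift of arithmetic Frobenius to a decomposition group at $v$.

Specialization identifies the maximal prime-to-$p$ quotients of $\pi$ and $\pi_1^{\text{\'et}}(X_{v,\overline{\mathbb{F}}_q})$. It respects the outer action of $\varphi$ and the inertia groups at the punctures \cite[Expos\'e XIII]{sga1}. Consider a representation of $\pi$ over a local field of residue characteristic $\ell$, all of whose residual constituents occur in $\bar\rho$. It sends $\ker\bar\rho$ to a pro-$\ell$ group, so it factors through the prime-to-$p$ quotient. We may therefore study such representations, and extensions between them, on $X_v$.

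An eigenvalue $\alpha$ of $\varphi^m$ has \emph{weight $w$} if $\alpha$ is algebraic and all its complex absolute values equal $q^{-mw/2}$. Thus $\mathbb{Q}_\ell(1)$ has weight $-2$. We use the following results of Lafforgue \cite[Th\'eor\`eme VII.6]{lafforgue} and Deligne \cite[1.3.4, 3.2.3, 3.3.5]{weilii}.

\begin{theorem}\label{purity}
\leavevmode
\begin{enumerate}
\item An irreducible $\Ql$-local system on $X_{v,\overline{\mathbb{F}}_q}$ which is fixed by $\varphi^m$ descends to a lisse sheaf on $X_{v,\mathbb{F}_{q^m}}$ which is pure of weight zero.
\item If $M$ is a lisse sheaf on $X_{v,\mathbb{F}_{q^m}}$, pure of weight zero, then its geometric $H^1$ has weights $\geq 1$, and $H^1_{\mathrm{par}}(M)$ is pure of weight one.
\end{enumerate}
\end{theorem}

\section{Properties of periodic representations}
We call a point of $\sX$ \emph{periodic} if it is fixed by a positive power of $\varphi$.

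\subsection{Weights of the cotangent space}
\begin{lemma}\label{cotangent}
If $x\in\sX$ is fixed by $\psi=\varphi^m$, then every eigenvalue of $\psi$ on $\fm_x/\fm_x^2$ has weight $\leq -1$.
\end{lemma}
\begin{proof}
Let $V_1,\dots,V_s$ be the distinct irreducible constituents of $\rho_x$. We may replace $\psi$ by a power. So assume that $\psi$ fixes each $V_a$ and that $X_v$ has an $\mathbb{F}_{q^m}$-point. Use this point as base point, so that $\psi$ acts on the geometric fundamental group. By Theorem \ref{purity}(1), we may regard each $V_a$ as a pure sheaf of weight zero.

Put $C=(R\otimes_\sO\Ql)/\fm_x^2$. Let $B$ be the $\Ql$-span of $\pi$ in $\mathscr{E}\otimes_RC$. This is a finite-dimensional algebra on which $\psi$ acts, and the trace $T:B\to C$ is equivariant. Let $\fn$ be the kernel of the surjection $B\to\prod_a\on{End}(V_a)$. An element $b\in\fn$ has characteristic polynomial $t^n$ modulo $\fm_x$. By the Cayley--Hamilton identity, $b^{2n}=0$. Hence $\fn$ is the radical of $B$, and is nilpotent.

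\emph{Step 1: $T(\fn)=\fm_x/\fm_x^2$.} The left side is contained in the right, so it is an ideal of $C$. The induced map $T:B/\fn\to C/T(\fn)$ is linear and kills commutators. It therefore equals $\sum_aT(e_a)\on{Tr}_{V_a}$, where $e_a\in B$ is an idempotent lifting a rank one idempotent of $\on{End}(V_a)$.

The pseudocharacter identity for an idempotent $e$ reads
$$T(e)(T(e)-1)\cdots(T(e)-n)=0.$$
As $C$ is a local $\mathbb{Q}$-algebra, each $T(e_a)$ is an integer. So all traces lie in $\Ql\subset C/T(\fn)$. By (R1) and Newton's identities, traces generate $C$. Thus $C/T(\fn)=\Ql$.

\emph{Step 2: $\fn$ has weights $\leq-1$.} Let $\pi$ act by left multiplication on
$$0\to\fn/\fn^2\to B/\fn^2\to B/\fn\to 0.$$
Every $\pi$-map $B/\fn^2\to V_a$ is $B$-linear, and so kills $\fn$. The connecting homomorphism is therefore a $\psi$-equivariant injection
$$\on{Hom}_\pi(\fn/\fn^2,V_a)\hookrightarrow H^1(\pi,\on{Hom}(B/\fn,V_a)).$$
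As a sheaf, $B/\fn$ is the sum over $b$ of $V_b$ tensored with the dual of its stalk at the base point. So it is pure of weight zero. By Theorem \ref{purity}(2), the source of the injection has weights $\geq 1$. Consequently
$$\fn/\fn^2\simeq\bigoplus_aV_a\otimes\on{Hom}_\pi(\fn/\fn^2,V_a)^\vee$$
has weights $\leq-1$. Finally, $\fn^j/\fn^{j+1}$ is a quotient of $(\fn/\fn^2)^{\otimes j}$ for every $j\geq 1$.
\end{proof}

\subsection{Finiteness modulo $\ell$}
The next theorem was conjectured by de Jong \cite{dejong}. It is our only use of the hypothesis $\ell\neq 2$.

\begin{theorem}[Gaitsgory \cite{gaitsgory}]\label{dejong}
Let $U$ be a smooth, geometrically connected curve over a finite field. Let $L$ be a local field of odd characteristic $\ell$, different from the characteristic of $U$. Every continuous representation $\pi_1^{\text{\'et}}(U)\to GL_n(L)$ has finite image on the geometric fundamental group.
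\end{theorem}

Write $J_m$ for the ideal generated by all elements $\varphi^mf-f$.

\begin{prop}\label{fixed-scheme}
For each $m\geq 1$, the ring $R/J_m$ is finite over $\sO$, and $(R/J_m)[1/\ell]$ is a finite product of fields. In particular $\varphi^m$ has finitely many fixed points in $\sX$.
\end{prop}
\begin{proof}
Suppose that $R/(\ell,J_m)$ is infinite. Then it has a quotient which is a one-dimensional domain. Normalizing, we obtain a local map $y:R/J_m\to\mathbb{F}'[[t]]$, with $\mathbb{F}'$ finite, whose image is not contained in $\mathbb{F}'$. By (R2) and (R3), $y$ corresponds to a continuous representation over a finite extension $L$ of $\mathbb{F}'((t))$ which is a sum of absolutely irreducible ones. Each summand $\tau$ is fixed by some power $\psi$ of $\varphi$.

View $\tau$ on $X_{v,\overline{\mathbb{F}}_q}$, and choose a matrix $\Phi$ intertwining it with its conjugate by a lift of $\psi$. After enlarging $L$, we may take $\det\Phi=1$. Since $\Phi$ normalizes the order spanned by the image of $\tau$, it lies in a compact group. So $\tau$ extends continuously to the arithmetic fundamental group over a finite field, and Theorem \ref{dejong} shows that $\tau$ has finite image.

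All characteristic polynomials at $y$ are therefore constant, contradicting (R1). Thus $R/(\ell,J_m)$ is finite, and $R/J_m$ is finite over $\sO$ by completeness.

At a fixed point $x$ of $\varphi^m$, Lemma \ref{cotangent} shows that $\varphi^m-1$ is invertible on $\fm_x/\fm_x^2$. So $J_m$ generates $\fm_x/\fm_x^2$. Hence the finite $E$-algebra $(R/J_m)[1/\ell]$ has no non-zero tangent vectors, and is reduced.
\end{proof}

\section{Dynamics on invariant subvarieties}
\subsection{Density of periodic points}
We need the following consequence of the annihilation theorems of Roberts and Schenzel. If $A$ is a complete Noetherian local domain of dimension $d+1$, there is a non-zero $c\in A$ such that
\begin{equation}\label{annihilator}
c\cdot\bigl((y_1,\dots,y_d):y_{d+1}\bigr)\subset(y_1,\dots,y_d)
\end{equation}
for \emph{every} system of parameters $y_1,\dots,y_{d+1}$. One may take any non-zero element in the product of the annihilators of $H^0_\fm(A),\dots,H^d_\fm(A)$; see \cite[\S8.1]{bh}.

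\begin{prop}\label{closing}
Let $(A,\fm)$ be a complete Noetherian local $\sO$-algebra with residue field $\mathbb{F}$, which is a domain of characteristic zero. Let $\varphi$ be an $\sO$-automorphism of $A$. Suppose that for every $m\geq1$ the ring $A/(\ell,J_m)$ is finite and $(A/J_m)[1/\ell]$ is reduced. If $f\in A$ vanishes at every periodic $\Ql$-point of $A$, then $f=0$.
\end{prop}
\begin{proof}
Write $A=\sO[[t_1,\dots,t_d]][a_1,\dots,a_s]$, finite over the power series ring. Let $Q_i$ be the minimal polynomial of $a_i$ over that ring, and put $\delta=\prod_iQ_i'(a_i)$. Since $A$ has characteristic zero, $\delta\neq0$. Fix $c$ as in \eqref{annihilator}. We will show that
$$c\,\delta^sf\in J_m\quad\text{for every }m.$$
This suffices. Indeed, $\varphi$ has finite order on each finite ring $A/\fm^N$, so $\bigcap_mJ_m=0$.

\emph{Step 1.} Fix $m$, and write $J=J_m$ and $\Delta b=\varphi^mb-b$. The ideal $J\subset\fm$ is generated by the $\Delta t_j$ and the $\Delta a_i$. Apply $\varphi^m$ to the equation $Q_i(a_i)=0$. Modulo the $\Delta t_j$, the coefficients of $Q_i$ do not change. Taylor expansion gives $Q_i'(a_i)\Delta a_i\in(\Delta t_1,\dots,\Delta t_d)+J^2$. Therefore
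$$\delta J\subset(\Delta t_1,\dots,\Delta t_d)+J^2.$$

\emph{Step 2.} We choose $g_j\in\Delta t_j+J^2$ such that $\ell,g_1,\dots,g_d$ is a system of parameters. Suppose that $j\leq d$ and that $A/(\ell,g_1,\dots,g_{j-1})$ has dimension $d-j+1$. Its minimal primes of that dimension do not contain $J^2$, since $(\ell,J)$ is $\fm$-primary. By prime avoidance for cosets \cite[Theorem 124]{kaplansky}, some $g_j\in\Delta t_j+J^2$ lies in none of them. This completes the induction.

Put $\fq=(g_1,\dots,g_d)\subset J$. By Nakayama's lemma, $J/\fq$ is generated by the $s$ elements $\Delta a_i$. By Step 1, $\delta\cdot(J/\fq)\subset J\cdot(J/\fq)$. The determinant trick now gives $u\in A$ with
$$u\equiv\delta^s\bmod J,\qquad uJ\subset\fq.$$

\emph{Step 3.} The element $f$ vanishes at all points of the reduced finite $E$-algebra $(A/J)[1/\ell]$. So $\ell^ef\in J$ for some $e\geq1$, and hence $\ell^euf\in\fq$. Apply \eqref{annihilator} to the system of parameters $g_1,\dots,g_d,\ell^e$. We get $cuf\in\fq\subset J$, and thus $c\,\delta^sf\in J$.
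\end{proof}

\begin{corollary}\label{periodic-dense}
If a closed subset $Z\subset\sX$ is stable under a positive power of $\varphi$, then periodic points are dense in $Z$.
\end{corollary}
\begin{proof}
Each irreducible component is stable under some power of $\varphi$. Apply Proposition \ref{closing} to that power. Its hypotheses hold by Proposition \ref{fixed-scheme}, since a quotient of a finite product of fields is reduced.
\end{proof}

\subsection{From periodic points to arithmetic points}
\begin{lemma}\label{arcs}
Let $x\in\sX$ take values in a finite extension $L$ of $E$. There is an open subgroup $G_0\subset G_k$ with the following property. For $\sigma_1,\dots,\sigma_h\in G_0$ and $f\in R$, the function
$$(t_1,\dots,t_h)\mapsto f(\sigma_1^{t_1}\cdots\sigma_h^{t_h}x)$$
on $\mathbb{Z}_{\geq0}^h$ is given by an element of the Tate algebra $\sO_L\langle t_1,\dots,t_h\rangle$.
\end{lemma}
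\begin{proof}
We argue as in \cite[\S4.1]{litt}. Present $R$ as a quotient of $\sO[[\mathbf{z}]]$, with $\mathbf{z}=(z_1,\dots,z_s)$. Let $\varpi$ be a uniformizer of $L$, and choose $N$ with $\varpi^{N-1}\in\ell^2\sO_L$. Let $G_0$ be the kernel of the action on $R/\fm_R^N$.

An element of $G_0$ acts on the coordinates of points by a tuple of power series $H(\mathbf{z})\equiv\mathbf{z}\bmod(\fm_\sO,\mathbf{z})^N$. The rescaled tuple $\varpi^{-1}H(\varpi\mathbf{z})$ lies in $\sO_L\langle\mathbf{z}\rangle^s$ and is congruent to $\mathbf{z}$ modulo $\ell^2$. By \cite[Theorem 1]{poonen}, the $t$-th iterate of such a tuple is given by a single element of $\sO_L\langle\mathbf{z},t\rangle^s$. Compose these interpolations for $\sigma_1,\dots,\sigma_h$, evaluate at $\varpi^{-1}\mathbf{z}(x)\in\sO_L^s$, and substitute into $f(\varpi\mathbf{z})\in\sO_L\langle\mathbf{z}\rangle$.
\end{proof}

In particular, these orbit maps extend continuously to $\mathbb{Z}_\ell^h$.

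\begin{lemma}\label{constant-arcs}
Let $x$ be fixed by $\psi=\varphi^m$. Let $\fg$ be a finite-dimensional $\mathbb{Q}_\ell$-vector space on which $\psi$ acts with weights $\leq0$. Let $e$ be a map from a neighborhood of $0\in\fg$ to $\sX$, with $e(0)=x$ and $e(\psi\xi)=\psi e(\xi)$ near $0$. Suppose that $f\circ e$ is analytic at $0$ for every $f\in R$. Then each $f\circ e$ has constant Taylor series.
\end{lemma}
\begin{proof}
Taylor expansion is a $\psi$-equivariant homomorphism from $R\otimes_\sO\Ql$ to the ring of formal functions on $\fg$. Suppose that it does not kill $\fm_x$. Let $j\geq1$ be the least degree which occurs in the image of $\fm_x$. We obtain a non-zero equivariant map
$$\fm_x/\fm_x^2\to\on{Sym}^j(\fg^\vee)\otimes\Ql.$$
The target has weights $\geq0$, contradicting Lemma \ref{cotangent}.
\end{proof}

\begin{prop}\label{periodic-arithmetic}
Let $K$ be of cyclotomic type or cohomological. Then every periodic $K$-invariant point $x\in\sX$ is arithmetic.
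\end{prop}
\begin{proof}
Let $\psi=\varphi^m$ fix $x$. We may enlarge $k$ and $K$, replacing $\psi$ by a power which lies in the new $G_k$.

\emph{Case 1: $K$ is of cyclotomic type.} We may assume that $F\subset k$ and $K=F^{\mathrm{ab}}k^{\mathrm{rad}}$. Then $K/k$ is Galois, so $\on{Gal}(K/k)$ acts on the orbit of $x$. Put $K_0=kF^{\mathrm{ab}}$, an abelian extension of $k$ which contains $\mu_\infty$. By Kummer theory, $\on{Gal}(K/K_0)$ is abelian and $G_k$ acts on it by conjugation through $\chi$.

Let $G_0$ be as in Lemma \ref{arcs}, and take $u\in G_0\cap G_{K_0}$. The arc $e(t)=u^tx$, for $t\in\mathbb{Z}_\ell$, satisfies $\psi e(t)=e(q^mt)$. Apply Lemma \ref{constant-arcs} with $\fg=\mathbb{Q}_\ell(1)$. Each $f\circ e$ is given by one power series on all of $\mathbb{Z}_\ell$, so $e$ is constant and $ux=x$. It follows that $\Omega=G_{K_0}\cdot x$ is finite.

Now let $\sigma\in G_k$. Since $K_0/k$ is abelian, $\psi\sigma\Omega=\sigma\psi\Omega=\sigma\Omega$. So $\sigma x$ is fixed by $\psi^{(\#\Omega)!}$. There are finitely many such points, by Proposition \ref{fixed-scheme}.

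\emph{Case 2: $K$ is cohomological.} The group $\Gamma=\on{Gal}(K/k)$ acts on the orbit of $x$. It is an $\ell$-adic Lie group whose Lie algebra $\fg\subset\on{End}H^i(Y_{\Qb},\mathbb{Q}_\ell)$ is pure of weight zero. Choose $\sigma_1,\dots,\sigma_h\in G_0$ whose images in $\Gamma$ are the exponentials of a basis of $\fg$. Then $(t_j)\mapsto\sigma_1^{t_1}\cdots\sigma_h^{t_h}$ is an analytic chart near $1\in\Gamma$.

By Lemma \ref{arcs}, we may apply Lemma \ref{constant-arcs} to $e(\xi)=\exp(\xi)x$. The power series of Lemma \ref{arcs} are therefore constant. Hence a neighborhood of $1$ in $\Gamma$ fixes $x$.
\end{proof}

Combining this with Corollary \ref{periodic-dense} gives:

\begin{corollary}\label{arithmetic-dense}
Let $K$ be of cyclotomic type or cohomological. Let $Z\subset\sX$ be a closed set of $K$-invariant points which is stable under an open subgroup of $G_k$. Then arithmetic points are dense in $Z$.
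\end{corollary}

\begin{proof}[Proof of Theorem \ref{density}]
The $K$-invariant locus is cut out by the elements $T(\tilde\sigma g\tilde\sigma^{-1})-T(g)$, for $\sigma\in G_K$ and $g\in\pi$. Since $G_K$ is normal in $G_k$, this locus is preserved by the stabilizer of $\bar\rho$, which is open. Apply Corollary \ref{arithmetic-dense}.
\end{proof}

\section{Descent from cyclotomic fields}
In this section $K$ is of cyclotomic type.

\subsection{Hodge--Tate representations}
\begin{lemma}\label{hodge-tate}
Let $x\in\sX$ be arithmetic, with $\rho_x$ irreducible. As a representation of a sufficiently small open subgroup of $G_k$, the space $T_x$ is Hodge--Tate at all places above $\ell$.
\end{lemma}
\begin{proof}
Extend $\rho_x$ to a local system $\mathbb{L}$ on $X_{k'}$, with $k'/k$ finite. Then $T_x=H^1(X_{\Qb},\on{ad}\mathbb{L})$ as representations of $G_{k'}$. Petrov \cite{petrov} proves that a geometrically irreducible $\Ql$-local system on a smooth variety over a finite extension of $\mathbb{Q}_\ell$ becomes de Rham after twisting by a Galois character. So $\on{ad}\mathbb{L}$ is de Rham at each place above $\ell$. The cohomology of a de Rham local system on a smooth algebraic variety is de Rham \cite[Theorem 1.1]{dllz}, and in particular Hodge--Tate.
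\end{proof}

\begin{lemma}\label{tate-line}
Let $k'$ be a number field. Let $V\neq0$ be a finite-dimensional $\Ql$-representation of $G_{k'}$ which is Hodge--Tate above $\ell$ and trivial on $G_{k'}\cap G_K$. Then the restriction of $V$ to some open subgroup contains $\Ql(j)$ for some $j\in\mathbb{Z}$.
\end{lemma}
\begin{proof}
We may assume that $F\subset k'$ and $K=F^{\mathrm{ab}}(k')^{\mathrm{rad}}$. The abelian group $\on{Gal}(K/k'F^{\mathrm{ab}})$ has an eigenvector in $V$, with character $\theta$ say. All the conjugates $\theta^{\chi(\sigma)}$, for $\sigma\in G_{k'}$, also occur in $V$. So they are finite in number. As $\chi$ has open image, $\theta$ has finite order.

After enlarging $k'$, the space of invariants of $G_{k'F^{\mathrm{ab}}}$ in $V$ is therefore non-zero. It contains a character $\eta$ of $\on{Gal}(k'F^{\mathrm{ab}}/k')$. This group is open in $\on{Gal}(F^{\mathrm{ab}}/F)$, so $\eta$ extends to a character of $G_F$. The extension is Hodge--Tate, since that property can be checked over a finite extension.

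Hodge--Tate characters come from algebraic Hecke characters. Over a field with no CM subfield, an algebraic Hecke character is an integer power of the norm times a character of finite order. For both facts see \cite[Chapters II and III]{serre}. The lemma follows.
\end{proof}

\subsection{The proof}
For $N\geq1$, let $I_N\subset R$ be the ideal generated by the elements $\sigma f-f$, for $\sigma\in G_K$ and $f\in R$, together with the coefficients of the polynomials
$$\det(t-\gamma_i^N)-(t-1)^n\qquad(1\leq i\leq r).$$
Let $\sY_N\subset\sX$ be its zero set. If $K/k$ is Galois, then $\sY_N$ is $G_k$-stable by \eqref{branch-cycle}.

\begin{proof}[Proof of Theorem \ref{descent}]
Suppose first that $\rho$ is arithmetic. Then so is its pullback to any curve. By \eqref{branch-cycle}, the local eigenvalues are permuted by $\lambda\mapsto\lambda^a$ for all $a$ in an open subgroup of $\widehat{\mathbb{Z}}^\times$. Hence they are roots of unity. We now prove the converse.

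\emph{Step 1: reductions.} Let $X$ be a normal variety. The fundamental group of a dense smooth affine open surjects onto $\pi$. By the Lefschetz theorem \cite[Part II, \S5.1]{gm}, after a finite extension of $k$ there is a smooth curve $C\to X$ with $\pi_1^{\text{\'et}}(C_{\Qb})\to\pi$ surjective. Pullback to $C$ is injective on isomorphism classes and commutes with $G_k$. So we may assume that $X$ is a curve.

After a finite extension of $K$, each irreducible constituent of $\rho$ is $K$-invariant. So we may assume that $\rho$ is irreducible. Enlarging $k$ and $K$, we may also assume that we are in the setting of Section \ref{galois} and that $K/k$ is Galois.

For suitable $N$, the point $\rho$ lies in $\sY_N$. Let $Z$ be an irreducible component of $\sY_N$ containing it, with coordinate ring $A$. An open subgroup of $G_k$ preserves $Z$, and $G_K$ acts trivially on $A$. If $\dim Z=0$, then $\rho$ has finite orbit and we are done. We assume that $\dim Z>0$ and derive a contradiction.

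\emph{Step 2: choice of an arithmetic point.} For $a\in\mathbb{Z}[\pi]$, consider the matrix
$$M(a)=\bigl(T(gah)\bigr)_{g,h\in\pi}$$
with entries in $A$. At any point of $\on{Spec}A[1/\ell]$ it has rank at most $n^2$. The matrix $M(1)$ has rank $n^2$ exactly where the associated representation $\tau$ is absolutely irreducible. At such a point, $M(a)$ has rank $n\cdot\on{rk}\tau(a)$, because $\tau(\pi)$ spans the full matrix algebra.

There is a non-empty open subset of $\on{Spec}A[1/\ell]$ which is regular, and on which $M(1)$ and the matrices $M((\gamma_i^N-1)^j)$, for $1\leq i\leq r$ and $1\leq j\leq n$, have their generic rank. By Corollary \ref{arithmetic-dense}, it contains an arithmetic point $x$. Since $\rho\in Z$ is irreducible, so is $\rho_x$.

\emph{Step 3: a parabolic tangent vector.} As $x$ is a regular point and $\dim Z>0$, there is a homomorphism $A\to\Ql[[z]]$ lifting $x$ whose tangent vector $\xi\in T_xZ$ is non-zero. By (R4), it comes from a representation $\tilde\rho:\pi\to GL_n(\Ql[[z]])$ lifting $\rho_x$.

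The matrix $\nu_i=\tilde\rho(\gamma_i^N)-1$ is nilpotent. By the choice of $x$, the rank of $\nu_i^j$ over $\Ql((z))$ is at most its rank at $z=0$. The opposite inequality is automatic. So $\nu_i$ has the same Jordan type at both points of $\on{Spec}\Ql[[z]]$, and is a $\Ql[[z]]$-point of a single nilpotent orbit. Its derivative at $z=0$ is then tangent to that orbit.

This says that $\xi\in H^1(\pi,\on{ad}\rho_x)$ vanishes on the closed subgroup generated by $\gamma_i^N$. That subgroup has finite index in the inertia group, and the coefficients have characteristic zero. So $\xi$ vanishes on the whole inertia group. We conclude that
$$V=T_xZ\cap H^1_{\mathrm{par}}(\on{ad}\rho_x)\neq0.$$

\emph{Step 4: the contradiction.} Let $G_{k'}$ be a small open subgroup which fixes $x$ and preserves $Z$. It preserves $V$. The subgroup $G_{k'}\cap G_K$ acts trivially on $V$, because it acts trivially on $A$. By Lemmas \ref{hodge-tate} and \ref{tate-line}, some positive power of $\varphi$ has an eigenvalue of even weight on $V$. But $\on{ad}\rho_x$ is pure of weight zero, so $V$ is pure of weight one by Theorem \ref{purity}.
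\end{proof}

\subsection{Finiteness}
\begin{lemma}\label{YN-finite}
For every $N$, the set $\sY_N$ is finite. Consequently $(R/I_N)[1/\ell]$ is a finite $E$-algebra.
\end{lemma}
\begin{proof}
By Theorem \ref{descent}, every point of $\sY_N$ is arithmetic, hence periodic. There are only countably many periodic points, by Proposition \ref{fixed-scheme}. A component of positive dimension would be uncountable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{proper-finiteness}]
Let $X$ be proper and normal, and choose $C\to X$ as in Step 1 above. Pullbacks to $C$ have trivial local monodromy. So (1) follows from Lemma \ref{YN-finite} for $C$, with $N=1$. Part (2) follows from (1), since $\pi$ is topologically finitely generated and so has finitely many representations of rank $n$ over a given finite field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi-finite}]
We may assume that we are in the setting of Section \ref{galois}, that $K/k$ is Galois, and that each $P_i$ lies in $E[t]$. Let $w=(w_1,\dots,w_{rn})$ be the tuple of elements of $R$ given by the coefficients of the characteristic polynomials of the $\gamma_i$. Suppose the theorem fails. Then there is an irreducible closed set $Z_0$ of $K$-invariant points, of positive dimension, on which $w$ is constant. By \eqref{branch-cycle}, $w$ is also constant on each translate $\sigma Z_0$.

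Let $Z$ be an irreducible component of the closure of $\bigcup_{\sigma\in G_k}\sigma Z_0$, with coordinate ring $A$. The set $Z$ consists of $K$-invariant points and is stable under an open subgroup of $G_k$. The translates $\sigma Z_0$ which lie in $Z$ have dense union in $Z$.

At each point of such a translate, $Z$ has a non-zero tangent vector killed by every $dw_j$. Let $\widehat\Omega_{A/\sO}$ be the module of continuous differentials. The finite $A$-module
$$\widehat\Omega_{A/\sO}\big/(dw_1,\dots,dw_{rn})$$
then has dense support, and so has positive generic rank. Hence there is a non-zero $\sO$-derivation $\partial:A\to A$ which kills every $w_j$.

Choose $f\in A$ with $\partial f\neq0$. By Corollary \ref{arithmetic-dense}, there is an arithmetic point $x\in Z$ with $(\partial f)(x)\neq0$. It is quasi-unipotent at infinity, so it lies in some $\sY_N$. Consider the homomorphism
$$A\to\Ql[[z]],\qquad b\mapsto\sum_{j\geq0}(\partial^jb)(x)\frac{z^j}{j!}.$$
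It sends $w$ to the constant $w(x)$. The coefficients of $\det(t-\gamma_i^N)$ are polynomials in $w$, and $G_K$ acts trivially on $A$. So the composite $R\to\Ql[[z]]$ kills $I_N$. By Lemma \ref{YN-finite}, its image is algebraic over $E$, and therefore consists of constants. But the image of $f$ is not constant, a contradiction.
\end{proof}

\end{document}
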